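\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\usepackage[centering]{geometry}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\newcommand{\sA}{\mathscr A}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sO}{\mathscr O}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fv}{\mathfrak v}
\newcommand{\reg}{\mathrm{reg}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{example}[thm]{Example}
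\newtheorem{question}[thm]{Question}

\title[Log canonical Fano foliations]{Log canonical Fano foliations have linear transcendental part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the transcendental part of a log canonical Fano foliation on a klt projective variety, with no restriction on the dimension, the rank or the index. After a quasi-\'etale cover, it is generated by commuting linear vector fields. In particular, on a manifold such a foliation has a complete system of elementary first integrals. We also prove that the ambient variety is of Fano type, as expected by Cascini, Han, Liu, Meng, Spicer, Svaldi and Xie. Both results come from a structure theorem for foliated pairs with nef anti-log canonical divisor, whose proof rests on an interpolation theorem for jets along leaves.
\end{abstract}

\maketitle
\tableofcontents

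\section{Introduction}

A foliation $\sF\subset T_X$ on a normal complex projective variety is \emph{Fano} if $-K_{\sF}$ is an ample $\bQ$-Cartier divisor. The leaves of a Fano foliation contain algebraic subvarieties \cite{BM16,Bos01,CP19}, but they need not be algebraic. To separate the two behaviours, one writes $\sF$ as the pull-back of a \emph{purely transcendental} foliation $\sG$ under a rational fibration $\varphi:X\dashrightarrow T$. The fibres of $\varphi$ define the \emph{algebraic part} $\sF^a$, whose rank $r^a$ is the \emph{algebraic rank} of $\sF$, and $\sG$ is the \emph{transcendental part}.

Araujo--Druel \cite{AD19} and Liu \cite{Liu22} bounded $r^a$ from below by the index of $\sF$ and by the Seshadri constant of $-K_{\sF}$. These bounds control the rank of $\sG$, but they do not say what $\sG$ is. Even when they are attained on a manifold, $\sG$ is only identified as some purely transcendental foliation with trivial canonical class on a projective space \cite[Theorem 1.8]{Liu22}. Precise descriptions are known when the index is close to the rank, see \cite{AD13,AD14,AD17,Fig22}.

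A general description requires an assumption on singularities, since every purely transcendental foliation on a projective space is the transcendental part of a Fano foliation (Example \ref{e.nonlc}). We show that log canonicity, the usual assumption in this subject, is enough. It is only needed along the general leaf of $\sF^a$.

\begin{defn}\label{d.main}
Let $\sF$ be a foliation on a normal projective variety $X$ and let $\Delta\geq 0$ be a $\bQ$-divisor such that $K_{\sF}+\Delta$ is $\bQ$-Cartier. For a resolution $\rho:Y\to X$, let $\sF_Y$ be the induced foliation and write $K_{\sF_Y}+\Delta_Y=\rho^*(K_{\sF}+\Delta)$ with $\rho_*\Delta_Y=\Delta$.
\begin{enumerate}
\item The pair $(\sF,\Delta)$ is log canonical (lc) if, for every $\rho$, the coefficients of $\Delta_Y$ are at most $1$, and at most $0$ along $\sF_Y$-invariant divisors.
\item The pair $(\sF,\Delta)$ is generically lc if, for every $\rho$, the coefficients of $\Delta_Y$ along the divisors dominating $T$ are at most $1$.
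\item The transcendental part $\sG$ is linear if there are a birational model $T'\subset\bP^{\ell}$ of $T$ and commuting global vector fields on $\bP^{\ell}$ which are tangent to $T'$ and generate $\sG$ at a general point.
\end{enumerate}
\end{defn}

If $X$ is $\bQ$-factorial and $\Delta=0$, condition (2) says that the log algebraic part of a general leaf, introduced in \cite[\S 3.2]{Liu22}, is an lc pair. Our main result is the following.

\begin{thm}\label{t.fano}
Let $X$ be a klt projective variety and let $\sF$ be a Fano foliation on $X$ which is lc, or more generally generically lc.
\begin{enumerate}
\item The variety $X$ is of Fano type, and so is the normalisation of the closure of a general leaf of $\sF^a$. In particular, both are rationally connected.
\item There is a finite quasi-\'etale cover $\gamma:X'\to X$ such that the transcendental part of $\gamma^{-1}\sF$ is linear. If $X$ is smooth, then one can take $X'=X$.
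\end{enumerate}
\end{thm}

For an algebraically integrable lc Fano foliation, the fact that $X$ is of Fano type is the case $t=1$ of \cite[Theorem C]{CHL25}. The authors of that paper expect algebraic integrability to be unnecessary. Mascharak and Vassiliadis treated corank one foliations on threefolds \cite[Theorem 1.4]{MV26}. We obtain the statement for all Fano foliations by reducing it to the algebraically integrable case. Part (2) of the theorem allows one to integrate $\sF$ explicitly.

\begin{cor}\label{c.integrals}
Let $\sF$ be a generically lc Fano foliation of rank $r$ on an $n$-dimensional projective manifold, and set $k=r-r^a$. Then there are rational functions $x_1,\dots,x_k$ such that $\sF$ has $n-r$ independent first integrals, each of which is rational or of one of the forms
\[
\log u-\sum_{i=1}^k c_i\log x_i,\qquad u-\sum_{i=1}^k h_i\log x_i .
\]
Here $u$ is a rational function, the $c_i$ are constants and the $h_i$ are (possibly constant) rational first integrals of $\sF$. In particular, if $\sF$ has codimension one, then it is defined by a closed rational $1$-form.
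\end{cor}

Theorem \ref{t.fano} is deduced from a statement in which ampleness is weakened to nefness.

\begin{thm}\label{t.nef}
Let $X$ be a klt projective variety and let $(\sF,\Delta)$ be a generically lc pair such that $-(K_{\sF}+\Delta)$ is nef.
\begin{enumerate}
\item The reflexive pull-back of $\sF/\sF^a$ to some finite quasi-\'etale cover of $X$ is locally free and numerically flat. In particular, $K_{\sF}-K_{\sF^a}$ is $\bQ$-Cartier and numerically trivial.
\item The pairs $(\sF,\Delta)$ and $(\sF^a,\Delta)$ are lc.
\item Suppose that $\pi_1(X_{\reg})$ is finite, and let $\gamma:X'\to X$ be the quasi-\'etale cover extending the universal cover of $X_{\reg}$. Then the transcendental part of $\gamma^{-1}\sF$ is linear.
\end{enumerate}
\end{thm}

The closest earlier results are those of Druel \cite{Dru17} and Ou \cite{Ou21} on foliations with nef anti-canonical class that are regular or have a compact leaf, and the description of codimension one foliations with $K_{\sF}\equiv0$ in \cite{LPT18,Dru21,DO22}. Our use of semipositivity to control $K_{\sF}-K_{\sF^a}$ and the discrepancies follows \cite{Dru17}. The idea of playing the flatness of a sheaf of slope zero against the algebraicity of leaves appears in \cite{HP19}.

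To pass from the determinant of $\sF/\sF^a$ to the sheaf itself, and then to vector fields on $T$, we use the following theorem. It says that the Seshadri constant of an ample divisor along a leaf is infinite unless the leaf contains an algebraic curve.

\begin{thm}\label{t.jets}
Let $\sG$ be a foliation on a projective manifold $T$ and let $A$ be an ample divisor. Let $x$ be a point at which $\sG$ is regular, let $L$ be the germ of the leaf at $x$, and let $\fm\subset\sO_{L,x}$ be the maximal ideal. The following are equivalent.
\begin{enumerate}
\item The germ $L$ contains no branch of an algebraic curve through $x$.
\item For every integer $\lambda>0$, the restriction map
\[
H^0(T,mA)\longrightarrow \sO_T(mA)\otimes\sO_{L,x}/\fm^{\lambda m}
\]
is surjective for all $m\gg0$.
\end{enumerate}
\end{thm}

For translation invariant foliations on commutative algebraic groups, interpolation estimates of this kind are known from transcendence theory, see \cite{Fis05,FN14}. Our proof combines the dimension count of \cite{BM16,Bos01} with the differentiation of auxiliary sections, as in \cite{EKL95}.

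Section \ref{s.foliations} fixes notation and states the results that we quote. In Section \ref{s.jets} we prove Theorem \ref{t.jets} and deduce that a purely transcendental foliation has many twisted symmetric differentials. In Section \ref{s.flat} we compare this with an upper bound coming from semistability and prove Theorem \ref{t.nef} (1) and (2). The remaining statements are proved in Section \ref{s.linear}. Section \ref{s.examples} contains examples and two questions.

\section{Foliations}\label{s.foliations}

We work over $\bC$. Throughout, $X$ is a normal projective variety of dimension $n$ and $H$ is an ample Cartier divisor on $X$. Slopes are computed with respect to $H^{n-1}$. A variety $X$ is \emph{of Fano type} if there is a klt pair $(X,B)$ with $-(K_X+B)$ ample.

\subsection{The transcendental part}\label{s.setup}

A foliation is a saturated subsheaf $\sF\subset T_X$ closed under the Lie bracket. We allow $\sF=0$ and $\sF=T_X$. For a torsion free sheaf $\sE$ we denote by $K_{\sE}$ a Weil divisor with $\sO_X(-K_{\sE})\cong\det\sE$, and by $\Sym^{[i]}\sE$ the reflexive hull of $\Sym^i\sE$.

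A foliation is \emph{purely transcendental} if no algebraic curve through a very general point is tangent to it. Every foliation can be written as $\sF=\varphi^{-1}\sG$, where $\varphi:X\dashrightarrow T$ is dominant with irreducible general fibres and $\sG$ is purely transcendental \cite[Lemma 2.4]{LPT18}. This presentation is birationally unique. The foliation $\sF^a$ defined by $\varphi$ contains every algebraically integrable subfoliation of $\sF$, and its formation commutes with finite covers. We set
\[
\sQ=(\sF/\sF^a)^{**},\qquad k=\rank\sQ=\rank\sG .
\]

We take for $T$ a resolution of the subvariety of the Chow variety parametrising the leaves of $\sF^a$. Since the universal cycle is equidimensional, every prime divisor of $X$ dominates either $T$ or a prime divisor of $T$. Let $T_0\subset T$ be the open set on which $\sG$ is a subbundle of $T_T$, and put $\Omega=\sG^*|_{T_0}$. Let $X^\circ\subset X_{\reg}$ be the open set on which $\sF^a\subset\sF\subset T_X$ are subbundles and $\varphi$ is a flat morphism to $T_0$. By the choice of $T$, the complement of $X^\circ$ has codimension at least two. The image $T^\circ=\varphi(X^\circ)$ is open in $T$.

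Finally, let $\rho:Y\to X$ be a resolution which is an isomorphism over $X^\circ$ and such that $f=\varphi\circ\rho$ is a morphism. We put $Y_0=f^{-1}(T_0)$ and regard $X^\circ$ as an open subset of $Y_0$.

\begin{lem}\label{l.degree}
We have $K_{\sQ}\cdot H^{n-1}\geq0$. If equality holds, then $d\varphi$ induces an isomorphism $\sQ|_{X^\circ}\cong\varphi^*\sG$. If $X$ is smooth, then $K_{\sQ}$ is pseudoeffective.
\end{lem}

\begin{proof}
The differential $d\varphi$ gives an injective map $\sQ|_{X^\circ}\to\varphi^*\sG$ between locally free sheaves of rank $k$. Let $Z$ be the closure of the divisor of its determinant. Then $K_{\sQ}\sim\rho_*f^*K_{\sG}+Z$. As $\sG$ is purely transcendental, $K_{\sG}$ is pseudoeffective by \cite[Theorem 1.1]{CP19}, see also \cite[Theorem 3.3]{Liu22}. All three assertions follow.
\end{proof}

\subsection{Positivity}

We need the following form of the semipositivity theorem for relative log canonical divisors.

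\begin{thm}[{\cite[Theorem 3.4]{CP19}, \cite[Lemma 5.1]{ACSS21}}]\label{t.semipos}
Let $g:Y\to Z$ be a surjective morphism with connected fibres between projective manifolds, let $F$ be a general fibre and let $\sA$ be the foliation defined by $g$. Let $\Theta$ be a $\bQ$-divisor on $Y$ with simple normal crossing support and coefficients in $[0,1]$. If $K_F+\Theta|_F$ is pseudoeffective, then so is $K_{\sA}+\Theta$.
\end{thm}

A reflexive sheaf $\sE$ is \emph{pseudoeffective} if for every integer $b>0$ there is an integer $e>0$ such that $\Sym^{[be]}\sE\otimes\sO_X(eH)$ is generically generated by global sections.

\begin{thm}[{\cite[\S 3]{IMZ23}, see also \cite{HIM22,MW21}}]\label{t.flat}
Let $X$ be a klt projective variety and let $\sE$ be a pseudoeffective reflexive sheaf with $c_1(\sE)\cdot H^{n-1}=0$. Then there is a finite quasi-\'etale cover $\gamma:X'\to X$ such that $(\gamma^*\sE)^{**}$ is locally free and numerically flat.
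\end{thm}

The next lemma is standard.

\begin{lem}\label{l.exceptional}
Let $\rho:Y\to X$ be a resolution. Then every pseudoeffective $\rho$-exceptional $\bQ$-divisor $E$ is effective.
\end{lem}

\begin{proof}
Let $E=P+N$ be the divisorial Zariski decomposition. Intersecting with $\rho^*H^{n-1}$ shows that $N$ is exceptional, hence so is $P$. The restriction of $P$ to any prime divisor is pseudoeffective, so $P\leq0$ by the negativity lemma \cite[Lemma 3.3]{Bir12}. As $P$ is pseudoeffective, we get $P=0$.
\end{proof}

\section{Jets along leaves}\label{s.jets}

\subsection{Proof of Theorem \ref{t.jets}}

Suppose that $L$ contains a branch of an algebraic curve $C$. If the map in (2) is surjective, restriction to this branch gives $h^0(C,mA)\geq\lambda m$. This fails for $\lambda>A\cdot C$ and $m\gg0$. Thus (2) implies (1).

Now assume (1). We may suppose that $k=\rank\sG>0$. Choose $b>0$ and $s\in H^0(T,bA)$ with $s(x)\neq0$ such that, on $U=\{s\neq0\}$, the sheaf $\sG$ is a subbundle with a basis $\partial_1,\dots,\partial_k$. Put $R=\sO(U)$ and $R_m=s^{-m}H^0(T,mbA)\subset R$. After replacing $s$ by a power, $R_m$ is spanned by products of $m$ elements of $R_1$. By the Leibniz rule there is an integer $c\geq0$ with
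\[
\partial_iR_m\subset R_{m+c}\qquad\text{for all }i\text{ and }m.
\]
For $g\in R$, let $\ord(g)$ be the order of vanishing of $g|_L$ at $x$, which may be infinite. Fix an integer $\lambda>0$. Let $I\subset R$ be the ideal generated by all $g$ such that $g\in R_m$ and $\ord(g)\geq\lambda m$ for some $m\geq1$.

\begin{claim}\label{c.isolated}
The point $x$ is isolated in $V(I)\cap L$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c.isolated}]
Suppose that the germ $V(I)\cap L$ has an irreducible component $Z$ of positive dimension. Let $W\subset V(I)$ be its Zariski closure and put $w=\dim W$. If $w=\dim Z$, then $Z$ is a branch of $W$ at $x$, and so it contains a branch of an algebraic curve through $x$. Hence $w>\dim Z$ by (1).

Let $e$ be the generic rank of $\sG|_W\to N_{W/T}$. On a dense Zariski open set $W^\circ\subset W_{\reg}$, the kernel of this map is a regular foliation of rank $k-e$. As $Z$ is Zariski dense in $W$, a small representative of $Z$ has a point in $W^\circ$ which lies on no other component of $V(I)\cap L$. The local leaf of the kernel through this point is contained in $W\cap L$, and therefore in $Z$. So $k-e\leq\dim Z<w$, that is,
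\begin{equation}\label{e.excess}
w+e>k .
\end{equation}

Put $\mu=\lambda(c+1)+1$ and let $g\in R_m$ satisfy $\ord(g)\geq\mu m$. Let $D$ be a product of at most $m$ of the $\partial_i$. Then $Dg\in R_{(c+1)m}$ and $\ord(Dg)\geq\lambda(c+1)m$, so $Dg\in I$. Consequently, for every $y\in W$, the restriction of $g$ to the leaf through $y$ vanishes at $y$ to order greater than $m$.

Choose $u_1,\dots,u_w\in R$ which are algebraically independent on $W$. Choose $v_1,\dots,v_e$ in the ideal of $W$ such that the matrix $(\partial_iv_j)$ has rank $e$ at a general point $y\in W$. Let $p$ be such that all these functions lie in $R_p$. On the leaf through $y$, the $v_j$ are part of a system of coordinates centred at $y$. Let $P$ be a non-zero polynomial in $w+e$ variables of degree at most $m/p$. For general $y\in W$, the order at $y$ of $P(u,v)$ on this leaf is the lowest degree in $v$ occurring in $P$, so it is at most $m$. By the previous paragraph, $\ord(P(u,v))<\mu m$.

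Thus the space of polynomials of degree at most $m/p$ in $w+e$ variables injects into $\sO_{L,x}/\fm^{\mu m}$. The dimension of the first space grows like $m^{w+e}$ and that of the second like $m^k$. This contradicts \eqref{e.excess}.
\end{proof}

By the claim, finitely many of the given generators $g_i$ of $I$ generate an $\fm$-primary ideal $\fa\subset\sO_{L,x}$. Replacing them by powers, we may assume that $g_i\in R_{m_0}$ and $\ord(g_i)\geq\lambda m_0$ with the same $m_0$ for all $i$. The map $R\to\sO_{L,x}/\fa$ is surjective and its target is finite dimensional, so some $R_{m_1}$ surjects onto $\sO_{L,x}/\fa$. Then $\fa^l/\fa^{l+1}$ is spanned by products of an element of $R_{m_1}$ with a monomial of degree $l$ in the $g_i$. Hence the composite
\[
R_{m_1+lm_0}\longrightarrow\sO_{L,x}/\fa^l\longrightarrow\sO_{L,x}/\fm^{\lambda lm_0}
\]
is surjective for every $l$. Since $\lambda$ is arbitrary, and every large multiple of $A$ has a section not vanishing at $x$, statement (2) follows. \qed

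\subsection{Symmetric differentials}

We return to the notation of Section \ref{s.setup}. Fix an ample divisor $A$ on $T$. After replacing $H$ by a multiple, we assume from now on that $H$ is very ample and that $\rho^*H-f^*A$ is linearly equivalent to an effective divisor.

\begin{prop}\label{p.lower}
Let $N$ be a positive integer. For $m\gg0$, put $j=N^2m$ and $q=(N+1)m$. Then
\[
\sum_{i=0}^{j}h^0\big(Y_0,f^*\Sym^i\Omega\otimes\rho^*\sO_X(qH)\big)\ \geq\ \binom{j+k}{k}\,h^0(X,NmH).
\]
\end{prop}

\begin{proof}
Let $J$ be the bundle on $T_0$ of $j$-jets of $\sO_T(mA)$ along the leaves of $\sG$. It is the dual of the sheaf of differential operators $\sO_T(mA)\to\sO_T$ of order at most $j$ along $\sG$. It has rank $\binom{j+k}{k}$ and a filtration with graded pieces $\Sym^i\Omega\otimes\sO_T(mA)$ for $0\leq i\leq j$.

Apply Theorem \ref{t.jets} at a very general point of $T$. For $m\gg0$, the jets of the sections of $mA$ generate $J$ at that point. So $f^*J$ contains a trivial subsheaf of full rank. Now tensor by the line bundle $\sO_Y(q\rho^*H-mf^*A)$, which has at least $h^0(X,NmH)$ independent sections, and use the filtration.
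\end{proof}

Observe that $\binom{j+k}{k}$ is the total rank of the bundles on the left. For large $N$, these bundles therefore have almost as many sections as if $\Omega$ were trivial, although the twist $q$ is small compared with $j$.

\section{Flatness of the transcendental part}\label{s.flat}

\subsection{Semistability}\label{s.semistable}

In this subsection $(\sF,\Delta)$ is a generically lc pair such that $M=-(K_{\sF}+\Delta)$ is nef.

Let $\sA\subset\sF$ be an algebraically integrable subfoliation. Let $\pi:W\to X$ be a log resolution of $(X,\Delta)$ on which $\sA_W$ is defined by a morphism $g:W\to Z$ with connected fibres onto a projective manifold. Write
\[
\Delta_W=\Delta^+-\Delta^-+\Delta^v,
\]
where $\Delta^v$ is $g$-vertical and $\Delta^\pm$ are effective $g$-horizontal divisors without common components. Note that $\Delta^-$ is $\pi$-exceptional.

\begin{lem}\label{l.semipos}
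The divisor $\Delta^--\Delta^v-(K_{\sF_W}-K_{\sA_W})$ is pseudoeffective. In particular, $(K_{\sF}-K_{\sA})\cdot H^{n-1}\leq0$.
\end{lem}

\begin{proof}
The divisor in question is $K_{\sA_W}+\Delta^++\pi^*M$. Since $\sA\subset\sF^a$, every $g$-horizontal divisor dominates $T$, so the coefficients of $\Delta^+$ are at most $1$. The foliation $\sF_W$ is the pull-back of a foliation on $Z$ by \cite[Lemma 6.7]{AD13}. Hence $K_{\sF_W}-K_{\sA_W}$ is trivial on a general fibre $F$ of $g$.

Let $A'$ be an ample $\bQ$-divisor on $W$. Choose an effective $\Theta\sim_{\bQ}\pi^*M+A'$ such that $\Delta^++\Theta$ has simple normal crossing support and coefficients at most $1$. Then
\[
K_F+(\Delta^++\Theta)|_F\sim_{\bQ}(\Delta^-+A')|_F,
\]
so $K_{\sA_W}+\Delta^++\Theta$ is pseudoeffective by Theorem \ref{t.semipos}. Letting $A'$ tend to zero proves the first assertion. For the second, intersect with $\pi^*H^{n-1}$ and use $\pi_*\Delta^v\geq0$.
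\end{proof}

\begin{prop}\label{p.semistable}
If $k>0$, then $\sQ$ is semistable of slope zero.
\end{prop}

\begin{proof}
Let $\sF^+$ be the term of the Harder--Narasimhan filtration of $\sF$ formed by the pieces of positive slope. It may be zero. It is closed under the Lie bracket for slope reasons, and it is algebraically integrable by \cite{BM16,KST07}. So $\sF^+\subset\sF^a$.

The quotient $\sF/\sF^+$ has no subsheaf of positive slope, and its degree is non-negative by Lemma \ref{l.semipos}. It is therefore semistable of slope zero. Its quotient $\sF/\sF^a$ has non-positive degree by Lemma \ref{l.degree}, and so it is also semistable of slope zero.
\end{proof}

\subsection{Pseudoeffectivity}

The next statement needs no assumption on singularities.

\begin{prop}\label{p.psef}
Let $\sF$ be a foliation on a normal projective variety. If $\sQ$ is non-zero and semistable of slope zero, then $\sQ^*$ is pseudoeffective.
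\end{prop}

\begin{proof}
After replacing $H$ by a further multiple, we may assume that $\sQ(H)$ is globally generated. By Flenner's theorem \cite{Fle84}, we may also assume that $\sQ|_C$ is semistable for the intersection $C$ of $n-1$ general members of $|H|$.

\smallskip
\emph{Step 1. An upper bound.} We show that every subsheaf $\sE\subset\Sym^{[i]}\sQ^*$ satisfies
\begin{equation}\label{e.upper}
h^0(X,\sE(qH))\leq\rank(\sE)\cdot H^n\cdot\binom{q+n}{n}\qquad\text{for all }q\geq0 .
\end{equation}
Take general successive hyperplane sections $X=X_n\supset\dots\supset X_1=C$. The sheaves $\sE|_{X_d}$ are torsion free, and $\sE|_C$ is contained in the semistable bundle $\Sym^i\sQ^*|_C$ of degree zero. So a twist of $\sE|_C$ by a line bundle of negative degree has no sections. It follows that $h^0(C,\sE(qH))$ is zero for $q<0$ and is at most $\rank(\sE)(qH^n+1)$ for $q\geq0$. Now \eqref{e.upper} follows by induction on $d$ from
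\[
h^0(X_d,\sE(qH))\leq\sum_{q'\leq q}h^0(X_{d-1},\sE(q'H)).
\]

\smallskip
\emph{Step 2. Global sections generate a subsheaf of almost full rank.} Fix $0<\delta<1/4$ and an integer $N\geq1/\delta$ with
\[
\Big(\frac N{N+1}\Big)^n>1-\frac{\delta^k}2 .
\]
Let $m\gg0$, $j=N^2m$ and $q=(N+1)m$. Put $s_i=\binom{i+k-1}{k-1}=\rank\Sym^{[i]}\sQ^*$. Let $r_i$ be the rank of the subsheaf of $\Sym^{[i]}\sQ^*\otimes\sO_X(qH)$ generated by global sections. By Lemma \ref{l.degree} we have $\sQ^*|_{X^\circ}\cong\varphi^*\Omega$. Hence Proposition \ref{p.lower} and \eqref{e.upper} give
\[
H^n\binom{q+n}{n}\sum_{i=0}^jr_i\ \geq\ h^0(X,NmH)\sum_{i=0}^js_i .
\]
As $m\to\infty$, the ratio $h^0(X,NmH)/\big(H^n\binom{q+n}n\big)$ tends to $(N/(N+1))^n$. Since $s_i$ is non-decreasing, for $m\gg0$ we obtain
\[
\sum_{i=0}^j(s_i-r_i)<\frac{\delta^k}2\sum_{i=0}^js_i\leq\delta^k\sum_{j/2\leq i\leq j}s_i .
\]
So there is an index $i\geq j/2$ with $s_i-r_i<\delta^ks_i$. Put $a=\lceil\delta i\rceil$. Then $s_a\geq\delta^{k-1}s_i$, and thus $s_i-r_i<s_a$.

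\smallskip
\emph{Step 3. End of proof.} Let $Q$ be the stalk of $\sQ$ at the generic point, a vector space over $\bC(X)$, and trivialise $H$ there. The global sections of $\Sym^{[i]}\sQ^*\otimes\sO_X(qH)$ span a subspace $S\subset\Sym^iQ^*$ of codimension less than $s_a$. We claim that the contraction map
\[
\Sym^aQ\otimes S\longrightarrow\Sym^{i-a}Q^*
\]
is surjective. Otherwise some non-zero $P\in\Sym^{i-a}Q$ annihilates its image. Then the annihilator of $S$ contains $P\cdot\Sym^aQ$, which has dimension $s_a$. This is a contradiction.

As $\sQ(H)$ is globally generated, it follows that $\Sym^{[i-a]}\sQ^*\otimes\sO_X((q+a)H)$ is generically generated. We have $q\leq4\delta i$, and $a\leq2\delta i$ for $m\gg0$. Hence $q+a\leq12\delta(i-a)$. Given $b$, choose $\delta<1/(12b)$ and put $e=i-a$. Taking $b$-th powers shows that $\Sym^{[be]}\sQ^*\otimes\sO_X(eH)$ is generically generated.
\end{proof}

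\subsection{Proof of Theorem \ref{t.nef} (1) and (2)}

Statement (1) is trivial if $k=0$. Otherwise it follows from Propositions \ref{p.semistable} and \ref{p.psef} and Theorem \ref{t.flat}.

For (2) we use the notation of Section \ref{s.semistable} with $\sA=\sF^a$. The resolution $W$ can be taken to dominate any given one. By (1) we can write
\[
K_{\sF_W}-K_{\sA_W}=\pi^*(K_{\sF}-K_{\sA})+E\equiv E
\]
with $E$ exceptional. Lemma \ref{l.degree}, applied to $\sF_W$, shows that $E$ is pseudoeffective, so $E\geq0$ by Lemma \ref{l.exceptional}. As $E$ is numerically trivial on a general fibre of $g$, it is vertical.

By Lemma \ref{l.semipos}, the divisor $\Delta^--\Delta^v-E$ is pseudoeffective. Its push-forward is $-\pi_*\Delta^v\leq0$, which must then vanish. So this divisor is exceptional, and it is effective by Lemma \ref{l.exceptional}. Taking vertical parts gives
\[
\Delta^v\leq\Delta^v+E\leq0 .
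\]
On the other hand, $K_{\sA_W}+\Delta_W+E=\pi^*(K_{\sA}+\Delta)$. The positive part of both $\Delta_W$ and $\Delta_W+E$ is $\Delta^+$. Its coefficients are at most $1$, and its components are invariant under neither $\sA_W$ nor $\sF_W$. Hence both pairs are lc. \qed

\section{Linearising the transcendental part}\label{s.linear}

We keep the notation of Section \ref{s.setup}. In this section we show that a trivialisation of $\sQ$ comes from linear vector fields on a model of $T$.

\subsection{Descending the trivialisation}

A section of $\varphi^*\Omega$ over $X^\circ$ could a priori vary along the fibres of $\varphi$, since these are not proper. Proposition \ref{p.lower} rules this out.

\begin{prop}\label{p.descent}
If $\sQ\cong\sO_X^{\oplus k}$, then $\sG|_{T^\circ}\cong\sO_{T^\circ}^{\oplus k}$.
\end{prop}

\begin{proof}
By Lemma \ref{l.degree}, the bundle $\varphi^*\Omega$ on $X^\circ$ has a basis $\eta_1,\dots,\eta_k$. We regard the $\eta_l$ as rational sections of $f^*\Omega$. It suffices to show that they have no pole along a prime divisor $E\subset Y$ dominating $T$. Indeed, as $f_*\sO_Y=\sO_T$, they are then pull-backs of rational sections of $\Omega$. These form a basis over $T^\circ$ because $X^\circ\to T^\circ$ is faithfully flat.

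For $q,j\geq0$ consider the space
\[
\Pi(q,j)=\bigoplus_{i=0}^jH^0\big(X^\circ,\varphi^*\Sym^i\Omega\otimes\sO_X(qH)\big)=H^0(X,qH)\otimes\bC[\eta_1,\dots,\eta_k]_{\leq j}.
\]
For $0\neq s\in\Pi(q,j)$, let $w(s)$ be the order of $s$ along $E$ as a rational section of the bundle $\bigoplus_if^*\Sym^i\Omega\otimes\rho^*\sO_X(qH)$. By Gauss's lemma, $w$ is additive on products.

Let $z$ be a local equation of $E$. Choose an integer $c>0$ such that $z^cf^*\Omega\subset\bigoplus_l\sO_Y\eta_l$ at the generic point of $E$, and such that every non-zero section of $qH$ vanishes along $E$ to order at most $cq$. The coefficients of $s$ as a polynomial in the $\eta_l$ vanish along $E$ to order at least $w(s)-cj$. Therefore
\begin{equation}\label{e.order}
w(s)\leq c(q+j)\qquad\text{for all }0\neq s\in\Pi(q,j).
\end{equation}

Suppose that $w(\eta_1)<0$. Let $N$ be large, let $m\gg0$, and put $j=N^2m$ and $q=(N+1)m$. Then $cq<j/2$. Put $j'=\lfloor j/(2c+2)\rfloor$. By \eqref{e.order}, every non-zero element $s$ of the subspace $\eta_1^{j-j'}\,\Pi(q,j')\subset\Pi(q,j)$ satisfies
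\[
w(s)\leq-(j-j')+c(q+j')<0 .
\]
The generic point of $E$ lies in $Y_0$. So this subspace meets the space of sections regular on $Y_0$ only in zero, and Proposition \ref{p.lower} gives
\[
\binom{j+k}{k}h^0(X,NmH)\leq\left(\binom{j+k}{k}-\binom{j'+k}{k}\right)h^0(X,qH).
\]
Letting $m\to\infty$ we get $(N/(N+1))^n\leq1-(2c+2)^{-k}$, which is false for large $N$.
\end{proof}

\subsection{Vector fields}

Take $A$ very ample and put $V=H^0(T^\circ,A)$. This space is finite dimensional, since it injects into the space of sections of a line bundle on $X^\circ$. It defines an embedding $T^\circ\subset\bP(V)$. Let $T'$ be the closure of $T^\circ$ in $\bP(V)$.

\begin{lem}\label{l.fields}
If $H^1(T,\sO_T)=0$, then every vector field $\sigma$ on $T^\circ$ is the restriction of a unique global vector field on $\bP(V)$ tangent to $T'$.
\end{lem}

\begin{proof}
Choose a finite morphism $p:X\to\bP^n$ and a line $l$ disjoint from $p(X\setminus X^\circ)$. Let $U$ be a connected Euclidean open neighbourhood of $l$ whose closure is disjoint from $p(X\setminus X^\circ)$. The set $\mathcal V=\varphi(p^{-1}U)$ is open and relatively compact in $T^\circ$. It has the following two properties.

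First, $\mathcal V$ meets every prime divisor of $T^\circ$. Indeed, the preimage of such a divisor is a non-empty divisor in $X^\circ$, and its closure in $X$ meets $p^{-1}(l)$.

Second, every meromorphic function $g$ on $\mathcal V$ is rational. Indeed, let $(e_i)$ be a basis of $\bC(X)$ over $\bC(\bP^n)$, with dual basis $(e_i^*)$ for the trace form. The traces $\mathrm{Tr}_p(e_i\varphi^*g)$ are meromorphic on $U$, hence rational by \cite[Theorem 3.3]{HM68}. So $\varphi^*g=\sum_i\mathrm{Tr}_p(e_i\varphi^*g)\,e_i^*$ is rational. It is constant on the general fibres of $\varphi$, so it comes from $\bC(T)$.

For small $t\in\bC$, the flow of $\sigma$ defines an open embedding $\phi_t:\mathcal V\to T^\circ$. By the second property, $\phi_t$ extends to a rational self-map of $T$. We have $\phi_s\circ\phi_t=\phi_{s+t}$ for small $s$ and $t$. So these maps are birational, and $t\mapsto\phi_t$ extends to a homomorphism from $\bC$ to the group of birational self-maps of $T$. By the first property, for small $t$ both $\phi_t$ and $\phi_{-t}$ are local isomorphisms into $T^\circ$ at the generic point of every prime divisor of $T^\circ$. Hence every $\phi_t$ is an isomorphism in codimension one from $T^\circ$ to itself.

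In particular $\bC$ acts on $\Pic(T^\circ)$, which is finitely generated because $H^1(T,\sO_T)=0$. A divisible group acts trivially on each of the finite groups $\Pic(T^\circ)/d\Pic(T^\circ)$, and therefore on $\Pic(T^\circ)$. Thus $\phi_t^*A\sim A$ on $T^\circ$, and $\phi_t$ is induced by an automorphism of $\bP(V)$ preserving $T'$. Since $T'$ is irreducible and non-degenerate, $\mathcal V$ contains a projective frame. So this automorphism is unique and depends holomorphically on small $t$. Differentiating at $t=0$ gives the required vector field, which is determined by its values on the frame.
\end{proof}

\begin{thm}\label{t.linear}
Let $\sF$ be a foliation on a normal projective variety $X$. Assume that $\sQ\cong\sO_X^{\oplus k}$ and that $H^1(Y,\sO_Y)=0$ for a resolution $Y$ of $X$. Then $\sG$ is linear. More precisely, it is generated by a $k$-dimensional abelian subalgebra $\fv\subset\mathfrak{pgl}(V)$ without non-zero nilpotent elements.
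\end{thm}

\begin{proof}
Regular functions on $T^\circ$ are constant. So by Proposition \ref{p.descent} the Lie algebra $\fv=H^0(T^\circ,\sG)$ has dimension $k$ and generates $\sG$. As $Y$ dominates $T$, we have $H^1(T,\sO_T)=0$. By Lemma \ref{l.fields}, $\fv$ is a subalgebra of the Lie algebra of the stabiliser of $T'$ in $\mathrm{PGL}(V)$.

Suppose that a connected algebraic subgroup has its Lie algebra in $\fv$. Its orbits in $T'$ are algebraic and tangent to $\sG$. It therefore fixes a very general point of $T'$, and so it is trivial. Now $[\fv,\fv]$ is an algebraic Lie algebra by Chevalley's theorem \cite[Corollary 7.9]{Bor91}, and so is the line spanned by a nilpotent element. Hence both are zero.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{t.nef} (3)]
The cover $\gamma$ factors through every quasi-\'etale cover of $X$. By (1), the sheaf $\sQ'=(\gamma^*\sQ)^{**}$ is locally free and numerically flat. It is the reflexive hull of the quotient of $\gamma^{-1}\sF$ by its algebraic part. A resolution $Y'$ of $X'$ is simply connected, so $H^1(Y',\sO_{Y'})=0$. The pull-back of $\sQ'$ to $Y'$ is an iterated extension of unitary flat bundles \cite[Theorem 1.18]{DPS94}, and is therefore trivial. Hence $\sQ'$ is trivial and Theorem \ref{t.linear} applies.
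\end{proof}

\begin{proof}[Proof of Theorem \ref{t.fano}]
By Theorem \ref{t.nef} (1) and (2), $\sF^a$ is an algebraically integrable lc Fano foliation. A klt projective variety carrying such a foliation is of Fano type \cite[Theorem C]{CHL25}. The smooth locus of a variety of Fano type has finite fundamental group \cite[Theorem 2]{Bra21}. Such a variety is also rationally connected \cite{Zha06}, hence simply connected if it is smooth. So (2) follows from Theorem \ref{t.nef} (3).

It remains to treat the leaves. Let $\nu:U\to X$ be the normalised universal family of leaves of $\sF^a$ over the Chow variety. A general fibre $F$ of this family is the normalisation of the closure of a general leaf. Write
\[
K_{\sF^a_U}+D=\nu^*K_{\sF^a},\qquad K_U+\Xi=\nu^*K_X ,
\]
with $D$ and $\Xi$ exceptional. The divisor $D$ is effective \cite[Remark 3.12]{AD14}, and its support contains every horizontal $\nu$-exceptional divisor \cite[Proposition 4.17]{Dru21}. Hence $B=((1-\varepsilon)D+\varepsilon\Xi)|_F$ is effective for small rational $\varepsilon>0$. The pair $(F,D|_F)$ is lc and $(F,\Xi|_F)$ is sub-klt, so $(F,B)$ is klt. Finally, $-(K_F+B)$ is the pull-back of the ample divisor $-(1-\varepsilon)K_{\sF^a}-\varepsilon K_X$ under the finite morphism $\nu|_F$. Thus $F$ is of Fano type.
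\end{proof}

\begin{proof}[Proof of Corollary \ref{c.integrals}]
By the two preceding proofs, Theorem \ref{t.linear} applies to $\sF$. Let $G\subset\mathrm{PGL}(V)$ be the smallest algebraic subgroup whose Lie algebra contains $\fv$. It is connected and commutative, so it is the product of a torus $\bG_m^a$ and a vector group. Put $K=\bC(T)^G$.

By Rosenlicht's cross-section theorem \cite[Theorem 10]{Ros56}, $\bC(T)$ is the function field of a quotient $G_K/S$ by a subgroup $S$ defined over $K$. A torus acting faithfully acts generically freely, so $S$ is unipotent and $G_K/S\cong\bG_m^a\times\bG_a^b$. Thus $\bC(T)=K(x_1,\dots,x_a,y_1,\dots,y_b)$, and every $\sigma\in\fv$ satisfies
\[
\sigma(K)=0,\qquad\sigma(x_l)=\lambda_l(\sigma)x_l,\qquad\sigma(y_l)\in K,
\]
for some linear forms $\lambda_l\in\fv^*$. As $\fv$ has no non-zero nilpotent element, the $\lambda_l$ span $\fv^*$. After renumbering, $\lambda_1,\dots,\lambda_k$ is a basis. Let $\sigma_1,\dots,\sigma_k$ be the dual basis. A transcendence basis of $K$, together with the functions
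\[
\log x_l-\sum_{i=1}^k\lambda_l(\sigma_i)\log x_i\quad(k<l\leq a),\qquad y_l-\sum_{i=1}^k\sigma_i(y_l)\log x_i\quad(1\leq l\leq b),
\]
gives $\dim T-k=n-r$ independent first integrals. If $n-r=1$, then either the first integral is rational or $K=\bC$. In both cases its differential is a closed rational $1$-form.
\end{proof}

\section{Examples and related questions}\label{s.examples}

Let $\sG$ be a purely transcendental foliation on $\bP^m$ with $K_{\sG}$ of degree $d$, and let $\sF$ be its pull-back under a linear projection $\bP^{m+s}\dashrightarrow\bP^m$, where $s\geq1$. Then $-K_{\sF}$ has degree $s-d$. The log algebraic part of a general leaf is $(\bP^s,(d+1)\Lambda)$, where $\Lambda$ is a hyperplane. So $\sF$ is Fano if and only if $s>d$, and it is generically lc if and only if $d=0$.

\begin{example}\label{e.linear}
If $\sG$ is generated at a general point by global vector fields, then $d\leq0$. Hence $d=0$, and $\sF$ is an lc Fano foliation by Theorem \ref{t.nef} (2). Conversely, suppose that $d=0$. Then $\sG$ is a trivial bundle by Theorem \ref{t.nef} (1), and $H^0(\bP^m,\sG)\subset\mathfrak{pgl}_{m+1}$ is abelian by the proof of Theorem \ref{t.linear}. This makes explicit the equality cases in \cite[Corollary 1.6]{AD19} and \cite[Theorem 1.8]{Liu22}.

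For instance, consider the commuting vector fields
\[
x_1\partial_{x_1}+\partial_y,\qquad x_2\partial_{x_2}+z\partial_y
\]
on $\bC^4\subset\bP^4$. They have the first integrals $z$ and $y-\log x_1-z\log x_2$. Taking residues shows that a leaf with $x_1x_2\neq0$ and $z\notin\bQ$ contains no algebraic curve. So non-constant coefficients $h_i$ do occur in Corollary \ref{c.integrals}.
\end{example}

\begin{example}\label{e.nonlc}
Taking $s>d$ shows that every purely transcendental foliation on $\bP^m$ is the transcendental part of a Fano foliation. Let $\sG$ be Jouanolou's foliation of degree two on $\bP^2$, which has $d=1$ and no invariant algebraic curve \cite{Jou79}. For $s=2$ we get a codimension one Fano foliation on $\bP^4$ with no invariant hypersurface. It is not defined by a closed rational $1$-form, since the polar divisor of such a form would be invariant. So log canonicity cannot be omitted from Theorem \ref{t.fano} (2) or Corollary \ref{c.integrals}.
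\end{example}

\begin{example}
Let $\sG$ be the foliation on an abelian surface $T$ defined by a constant vector field with Zariski dense orbits. No variety generically finite over $T$ is uniruled, so $\sG$ does not become linear on any cover. Thus Theorem \ref{t.nef} (3) needs an assumption on the fundamental group. Next, let $X$ be a normal projective cone over $T$ and let $\sF$ be the pull-back of $\sG$. Then $\sF$ is a generically lc Fano foliation, and $X$ is lc but not rationally connected. So in Theorem \ref{t.fano} the klt assumption on $X$ cannot be weakened to lc.
\end{example}

The following two questions are not settled by our arguments.

\begin{question}
In Theorem \ref{t.nef}, allow $\pi_1(X_{\reg})$ to be infinite. Does the restriction of $\sG$ to the Zariski closure of a general leaf become, after a generically finite cover, birational to a translation invariant foliation on a commutative algebraic group?
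\end{question}

\begin{question}[cf.\ {\cite[Theorem C]{CHL25}}]
Let $\sF$ be an lc foliation on a klt projective variety $X$ such that $-(tK_{\sF}+(1-t)K_X)$ is ample for some $0<t<1$. Is $X$ of Fano type? Here $K_{\sF}-K_{\sF^a}$ need not be numerically trivial.
\end{question}

\end{document}
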